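# Optimality of zigzag domain walls in thick soft ferromagnets under a transverse field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Landau–Lifshitz energy of a soft uniaxial ferromagnet in a field perpendicular to the easy axis. A domain wall normal to the field is predicted to fold into a zigzag. Moser obtained an upper bound from this pattern and a lower bound that does not match it. We close this gap for every field strength below saturation by computing the Γ-limit of the energy. Its surface tension is the convex envelope of the energy of planar Bloch walls: planar walls are optimal beyond an explicit critical tilt, and zigzags are optimal below it. No symmetry is imposed on competitors, and the recovery sequences are exactly divergence-free. As a consequence, we obtain the sharp wall energy in thick films.

**Keywords:** Γ-convergence, micromagnetics, zigzag wall, calibration, stream function.
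**MSC:** 49J45, 49S05, 78A30, 35B36.

## 1 Introduction

### 1.1 Model

A prime denotes projection onto the $x_1x_3$-plane, so that $x'=(x_1,x_3)$ and $m'=(m_1,m_3)$. The sample is a cylinder
$$\Omega=\{x\in\mathbb R^3 : x'\in\Omega',\ 0<x_2<1\}$$
over a bounded Lipschitz domain $\Omega'$. We fix $\alpha\in(0,\frac\pi2)$ and set $h=\cos\alpha$. Anisotropy with easy axis $\mathbf e_2$ and a field along $\mathbf e_1$ combine to the potential
$$W(m)=(m_1-h)^2+m_3^2,\qquad m\in\mathbb S^2,$$
whose zeros are $m^\pm=(\cos\alpha,\pm\sin\alpha,0)$. For $m\in H^1(\Omega,\mathbb S^2)$ we consider
$$E_\varepsilon(m)=\int_\Omega \Big(\varepsilon|\nabla m|^2+\frac1\varepsilon W(m)\Big)dx+\frac1{\varepsilon Q_\varepsilon}\|\nabla\cdot m\|^2_{\dot H^{-1}(\Omega)}, \tag{1}$$
where
$$\|\nabla\cdot m\|_{\dot H^{-1}(\Omega)}=\sup\Big\{\int_\Omega m\cdot\nabla\zeta\,dx:\zeta\in C_c^\infty(\Omega),\ \|\nabla\zeta\|_{L^2}\le1\Big\}.$$
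The material is soft: we assume that $Q_\varepsilon\to0$ as $\varepsilon\downarrow0$, at an arbitrary rate.

The simplest divergence-free transitions from $m^-$ to $m^+$ are the planar Bloch walls. Given a *tilt* $\theta\in[0,\frac\pi2]$, let
$$n=(\cos\theta,0,-\sin\theta),\qquad \tau=(\sin\theta,0,\cos\theta),$$
$$a=h\cos\theta,\qquad R=\sqrt{1-a^2},\qquad c=\frac{h\sin\theta}{R},\qquad\omega=\arccos c .$$
The Bloch wall with normal $n$ runs through the arc
$$m^\theta(t)=a\,n+R\cos t\;\tau+R\sin t\;\mathbf e_2,\qquad -\omega\le t\le\omega, \tag{2}$$
with $t$ a function of $x\cdot n/\varepsilon$. Its energy per area is $R^2\int\big(\dot t^2+(\cos t-c)^2\big)$, and the infimum over all profiles is
$$\sigma_B(\theta)=4R^2(\sin\omega-\omega\cos\omega). \tag{3}$$
By symmetry, the same value applies to every unit normal $\nu\perp\mathbf e_2$ with $|\nu_1|=\cos\theta$. We call $\theta$ the tilt of $\nu$.

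Alternating the normals $(\cos\theta,0,\pm\sin\theta)$ produces a *zigzag wall* of mean normal $\mathbf e_1$. Its energy per projected area is $\sigma_B(\theta)/\cos\theta$. The question is whether any three-dimensional structure does better.

### 1.2 Results

For $0<\theta<\frac\pi2$ set
$$K=\frac{cR^2}{a^2},\qquad K_*=\frac{(1+c^2)\,\omega-2c\sin\omega}{\sin\omega-c\,\omega}.$$

**Lemma 1.** *There is a unique $\theta_*\in(0,\frac\pi2)$ at which $K=K_*$. For $\theta\in[\theta_*,\frac\pi2)$ one has $K\ge K_*\ge\frac12(3-c)$.*

Let $\sigma_*=\sigma_B(\theta_*)/\cos\theta_*$. For a unit vector $\nu\perp\mathbf e_2$ of tilt $\theta$, define
$$\sigma(\nu)=\begin{cases}\sigma_*\cos\theta,&\theta\le\theta_*,\\ \sigma_B(\theta),&\theta\ge\theta_*.\end{cases}$$
The limiting configurations and their energy are
$$X_0=\{m\in BV(\Omega,\{m^-,m^+\}):\partial_2m=0\},\qquad E_0(m)=\int_{J_m}\sigma(\nu)\,d\mathcal H^2 .$$
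Here $J_m$ is the jump set, and its normal $\nu$ points into $\{m=m^+\}$. The next three statements say that $E_\varepsilon$ Γ-converges to $E_0$ in $L^1$.

**Proposition 1 (Compactness).** *If $\sup_\varepsilon E_\varepsilon(m_\varepsilon)<\infty$, then along a subsequence $m_\varepsilon\to m$ in $L^1(\Omega)$ with $m\in X_0$.*

**Theorem 1 (Lower bound).** *If $m_\varepsilon\to m\in X_0$ in $L^1(\Omega)$, then*
$$\liminf_{\varepsilon\downarrow0}E_\varepsilon(m_\varepsilon)\ge E_0(m).$$

**Theorem 2 (Upper bound).** *For every $m\in X_0$ there are $m_\varepsilon\in H^1(\Omega,\mathbb S^2)$ with $\nabla\cdot m_\varepsilon=0$, $m_\varepsilon\to m$ in $L^1(\Omega)$ and*
$$\limsup_{\varepsilon\downarrow0}E_\varepsilon(m_\varepsilon)\le E_0(m).$$

The lower bound rests on an inequality that holds at every fixed $\varepsilon$.

**Proposition 2 (Calibration).** *Let $\theta\in[\theta_*,\frac\pi2]$. There are Lipschitz maps $\Phi\colon\mathbb S^2\to\mathbb R^3$ and $p\colon\mathbb S^2\to\mathbb R$ and a constant $C$ with the following properties.*

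*(i) For every $m\in H^1(\Omega,\mathbb S^2)$ there is a vector field $Y$ with $|Y|\le C|\nabla m|$ such that, for all $\varepsilon>0$,*
$$\varepsilon|\nabla m|^2+\frac1\varepsilon W(m)\ \ge\ 2\,\nabla\cdot\big(\Phi(m)+\varepsilon Y\big)+2\,p(m)\,\nabla\cdot m\quad\text{in }\mathcal D'(\Omega). \tag{4}$$

*(ii) The vector $k_\theta=2\big(\Phi(m^+)-\Phi(m^-)\big)$ satisfies $k_\theta\cdot n=\sigma_B(\theta)$. Moreover, $k_{\theta_*}'=(\sigma_*,0)$.*

Applied to planar walls, (4) shows that $k_\theta\cdot\nu$ never exceeds the Bloch wall energy in direction $\nu$. Hence $\sigma$ is the convex envelope of that energy, both being extended 1-homogeneously. In particular,
$$\sigma_*=\min_{0\le\theta<\pi/2}\frac{\sigma_B(\theta)}{\cos\theta},\qquad \sigma(\nu)\ge\sigma_*|\nu_1|. \tag{5}$$

Our last result concerns a film $\Sigma=\mathbb R\times(\mathbb R/\ell\mathbb Z)\times(-1,1)$, with $\ell>0$ fixed, and its full stray field. Let $E_\varepsilon^{\rm film}$ be given by (1) on $\Sigma$, with the squared $\dot H^{-1}$-norm replaced by $\int|H|^2$. Here $H$ is the $L^2$ gradient field on $\mathbb R\times(\mathbb R/\ell\mathbb Z)\times\mathbb R$ that solves $\nabla\cdot(H+m\mathbf 1_\Sigma)=0$.

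**Corollary 1.** *For every $\alpha\in(0,\frac\pi2)$,*
$$\lim_{\varepsilon\downarrow0}\ \inf\Big\{E^{\rm film}_\varepsilon(m):\ m-m^\pm\in L^2(\Sigma\cap\{\pm x_1>0\})\Big\}=2\ell\,\sigma_* .$$

### 1.3 Outlook

**Size of the effect.** The untilted wall costs $\sigma_B(0)=4\sin^2\alpha$. Since $\sigma_B$ has negative derivative at $0$, folding is strictly favorable in every nonzero field. As $\alpha\downarrow0$, (3) and (5) give $\theta_*\to\frac\pi4$ and $\sigma_*=(\frac83+o(1))\alpha^3$.

**Finite quality factor.** The lower bound uses $Q_\varepsilon\to0$. For fixed $Q$ a wall may carry charges. A formal computation for small $\alpha$ then gives the optimal tilt $\sin^2\theta=\frac12(1-Q)_+$. We do not prove this.

**Open problem.** For fixed $Q>0$, is the surface tension still the convex envelope of the one-dimensional wall energy?

### 1.4 Structure of the paper

Section 2 describes the physical regime and earlier work. Section 3 contains the proofs of Proposition 1, Lemma 1 and Proposition 2. The two theorems and the corollary are proved in Section 4. In the Appendix we construct stray-field free polygonal walls and verify the scalar inequalities behind the calibration.

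## 2 Physical background

**Derivation of the model.** Consider a material with exchange length $d$ and quality factor $Q$ in the external field $Q\cos\alpha\,\mathbf e_1$. Up to a constant, its Landau–Lifshitz energy is (see [4, 5])
$$d^2\int|\nabla m|^2+Q\int W(m)+\int|H|^2 .$$
We measure length in units of the sample size $L$, divide the energy by $L^2d\sqrt Q$ and put $\varepsilon=d/(L\sqrt Q)$. This gives the coefficients in (1).

The $\dot H^{-1}$-norm in (1) accounts for volume charges only. It is a lower bound for $\|H\|_{L^2}$, so Theorem 1 also holds for the full stray field. In physical units, Corollary 1 says that for $Q\ll1$ a wall in a film of thickness $2L\gg d/\sqrt Q$ costs $(2\sigma_*+o(1))\,Ld\sqrt Q$ per unit length.

**Zigzag walls.** The folding of Bloch walls is a classical phenomenon, see [5, Section 3.6]. Moser [11] analyzed it in a three-dimensional model with uniaxial anisotropy and a transverse field. His zigzag construction and his lower bound leave a gap. Döring, Ignat and Otto [4, Section 2] record the optimality of the zigzag as an open question and do not treat it. Ignat and Moser [8] used entropies to prove optimality in a reduced two-dimensional model for small wall angles. We know of no sharp result for the three-dimensional problem in a nonzero field. For the sharp-interface limit in the absence of folding, see [2].

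**Stray-field free walls.** The treatment of asymmetric walls in [4] concerns the same energy in much thinner films. There, the core of the wall is exactly stray-field free, and what it cannot accommodate is handed to extended tails. The cost of the tails is detected by testing Maxwell's equation with a function that imitates the magnetostatic potential of the wall.

Our upper bound borrows the description of the core, and one step of our lower bound resembles this test.

- For the upper bound, the wall is described as in [4, Appendix] by a stream function with $|\nabla\psi|\le1$, and $m_2$ changes sign on a curve where $|\nabla\psi|=1$. The flux carried by the facets is released at the folds into tails, whose energy is negligible in our regime.
- For the lower bound, we test Maxwell's equation with the limiting potential of the tilted wall. Since the position of the wall is unknown, we write this potential as a function of $m_2$. This is the function $P$ in Section 3.3.

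The sign-change lemma of [4] enters the proof of Corollary 1.

**Entropies.** Inequalities like (4), including the use of a Jacobian as a null Lagrangian, go back to Jin and Kohn [9]; see also [7]. Entropies on $\mathbb S^2$ with a multiplier for the divergence appear in [6, 8].

What is new here is an ansatz that is affine in $m'$ on every circle of latitude. The defect in the calibration inequality is then a quadratic polynomial with a double zero on the wall, so that only its leading coefficients must be estimated. This is reminiscent of the convexity of Néel wall energies in $m_1$, used for instance in [3].

## 3 Compactness and calibrations

On $\mathbb S^2$ we use the coordinates
$$m=(\rho\cos\varphi,\,v,\,\rho\sin\varphi),\qquad \rho=\sqrt{1-v^2},$$
in which $W=\rho^2+h^2-2h\rho\cos\varphi$.

### 3.1 Compactness

*Proof of Proposition 1.* Let $\phi(v)=\int_0^v|\sqrt{1-w^2}-h|\,dw$. Since $W\ge(\rho-h)^2$,
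$$2\int_\Omega|\nabla\phi(m_{2,\varepsilon})|\,dx\le E_\varepsilon(m_\varepsilon). \tag{6}$$
The function $\phi$ is strictly increasing, and $W(m_\varepsilon)\to0$ in $L^1$. As in [10], a subsequence therefore converges in $L^1$ to some $m\in BV(\Omega,\{m^\pm\})$. The last term of (1) forces $\nabla\cdot m=0$. As $m'$ is constant, this means $\partial_2m_2=0$. ∎

### 3.2 The critical tilt

For $t\in[0,\omega]$ we write
$$q=\cos t,\qquad s=\sin t,\qquad \xi=q-c,$$
and a dot denotes $d/dt$. We will use twice that
$$\frac d{dt}\Big(\xi^2\tan\frac t2\Big)=\xi^2\Big(2+\frac1{1+q}\Big)-2(1-c)\,\xi. \tag{7}$$

*Proof of Lemma 1.* Let $I_k=\int_0^\omega\xi^k\,dt$. Integration shows that $K_*=c+2I_2/I_1$.

We have $I_2\le(1-c)I_1$ and, by concavity of $\xi$, also $(1-c)I_0\le2I_1$. Thus
$$\frac{d}{dc}\frac{I_2}{I_1}=\frac{I_0I_2-2I_1^2}{I_1^2}\le0.$$
As $\theta$ runs through $(0,\frac\pi2)$, $c$ increases from $0$ to $h$. So $K_*/c$ decreases from $+\infty$, while $K/c=R^2/a^2$ increases strictly to $+\infty$. This gives the unique $\theta_*$, and $K\ge K_*$ beyond it.

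Finally, we integrate (7) and apply Chebyshev's inequality to the decreasing function $\xi^2$ and the increasing function $1/(1+q)$:
$$2(1-c)I_1\le\Big(2+\frac{\tan(\omega/2)}{\omega}\Big)I_2\le\Big(2+\frac2\pi\Big)I_2\le\frac83I_2 .$$
Hence $K_*\ge c+\frac32(1-c)$. ∎

### 3.3 Calibrations

Fix $\theta\in[\theta_*,\frac\pi2)$ and put $b=a/R$. Then $c=Kb^2$ and $\tan\theta=Kb$. We parametrize the latitudes $0\le v\le\sin\alpha$ by $v=Rs$ with $t\in[0,\omega]$, so that
$$\rho^2=R^2(q^2+b^2)=q^2+a^2s^2. \tag{8}$$
Set
$$r=\frac cq\in(0,1],\qquad\mu=Kq,\qquad D=1+Kq,\qquad D_0=1+Kc=\frac1{\cos^2\theta},$$
$$F=\frac{(K+q)(D+D_0)}{D^2}-K-c,\qquad \gamma=\frac D{\xi^2}\Big(\int_t^\omega\xi F\Big)_+,\qquad j=\frac{Ks-\gamma}{D}.$$
The coefficients of the calibration are
$$g=\frac{Rr\gamma}{K},\qquad\beta=v+g\mu=R(s+c\gamma),\qquad B=R\,\xi j,$$
$$N=v\beta+\rho^2\Big(2-r-\frac{d\beta}{dv}\Big),\qquad M=vB+\rho^2\Big(2-r-\frac{dB}{dv}\Big).$$
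We also abbreviate
$$\Delta=(N^2+B^2-2gNB)-(\beta^2+M^2-2g\beta M),$$
$$U=(1-g^2)\,v\,(1+\mu),\qquad V=(v-g)N+(1-gv)B,\qquad Z=(1-gv)^2+1-g^2 .$$
All of these are functions of $t$ alone. The following lemma is proved in Appendix B.

**Lemma 2.** *There is $t_0\in[0,\omega]$, with $t_0=0$ if $\theta=\theta_*$, such that $\gamma$ vanishes on $[0,t_0]$ and is smooth on $[t_0,\omega]$. Moreover:*

*(i) $0\le g\le rv/2$ on $[0,\omega]$, and $0<b\beta(\omega)\le h$.*

*(ii) For $t\neq t_0$,*
$$\xi\,(qN-cvB)+b^2D\,(v\beta+\mu M)=D_0\,\rho^2 .$$

*(iii) On $(0,t_0)$ one has $0\le M\le\mu$ and $N^2+B^2\le v^2+\mu M$.*

*(iv) On $(t_0,\omega)$ one has $M=\mu+gv$. There is a Lipschitz function $\Lambda\ge0$ on $[0,\omega]$, vanishing on $[0,t_0]$, such that*
$$\Delta-2\Lambda V+\Lambda^2Z\le0\quad\text{on }(t_0,\omega).$$
*Wherever $\Lambda>0$, one has $V\le U$ and $\rho^2\le\frac13$. Finally, $\Lambda(\omega)\le\frac12\beta(\omega)$.*

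*Proof of Proposition 2.* For $\theta=\frac\pi2$, take $p=0$, $Y=0$ and
$$\Phi=-\mathbf e_3\int_0^v\frac{(\rho-h)_+}{\rho}\,dv .$$
Since $|\nabla m_2|\le\rho|\nabla m|$, (4) is Young's inequality, and (ii) is immediate. From now on let $\theta<\frac\pi2$.

**Step 1:** *Reduction to an inequality on the sphere.* Let $\Pi$ be the $3\times2$ matrix whose columns are the orthonormal tangent vectors
$$\mathbf t_1=(-v\cos\varphi,\rho,-v\sin\varphi),\qquad \mathbf t_2=(-\sin\varphi,0,\cos\varphi).$$
For a $3\times2$ matrix $A$, let $A'$ consist of its first and third rows. For a map $m$ put $X_{ik}=\partial_im\cdot\mathbf t_k$. Then $|X|=|\nabla m|$ and $\Pi:X=\nabla\cdot m$.

We will choose Lipschitz functions $\Psi_1,\Psi_3,\lambda$ and $P=P(v)$ on $\mathbb S^2$. Let $A$ be the matrix whose rows, in the frame $(\mathbf t_1,\mathbf t_2)$, are
$$d\Psi_1-m_1\,dP,\qquad 0,\qquad d\Psi_3-m_3\,dP .$$
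Setting
$$\Phi=\Big(\Psi_1-Pm_1,\ -\int_0^vP,\ \Psi_3-Pm_3\Big),\qquad p=P+\lambda,$$
we have
$$\nabla\cdot\Phi(m)+p(m)\nabla\cdot m=(A+\lambda\Pi):X. \tag{9}$$

Extend $g$ by zero to $v>\sin\alpha$, and as an odd function to $v<0$. Then $\Xi(v)=\int_{-1}^vg$ vanishes near both poles. Define
$$Y=\Xi(m_2)\,(\partial_3\varphi,0,-\partial_1\varphi),\qquad\text{where }\ \nabla\varphi:=\rho^{-2}(m_1\nabla m_3-m_3\nabla m_1).$$
This field satisfies $|Y|\le C|\nabla m|$ and
$$\nabla\cdot Y=g\det X'. \tag{10}$$
For $H^1$ maps, (10) follows from the chain rule and the identity $\partial_1(f\partial_3\tilde f)-\partial_3(f\partial_1\tilde f)=\partial_1f\,\partial_3\tilde f-\partial_3f\,\partial_1\tilde f$, valid for $f,\tilde f\in H^1$.

For $2\times2$ matrices write $[S]=|S|^2+2g\det S$. As $|g|<1$, the quadratic form $|X'|^2-2g\det X'$ is positive definite, and its dual form is $[\,\cdot\,]/(1-g^2)$. The second row of $A+\lambda\Pi$ has length $|\lambda|\rho$. Therefore
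$$2(A+\lambda\Pi):X\le\varepsilon\big(|X|^2-2g\det X'\big)+\frac1\varepsilon\Big(\frac{[A'+\lambda\Pi']}{1-g^2}+\lambda^2\rho^2\Big).$$
In view of (9) and (10), inequality (4) follows from
$$[A'+\lambda\Pi']+(1-g^2)(\lambda^2\rho^2-W)\le0. \tag{11}$$

Our functions will vanish at $v=0$ and are extended as odd functions of $v$. This preserves (11), so we only consider $v\ge0$. The functions $\Psi_i$ and $P$ will be smooth on the closed zones between finitely many circles of latitude. On the preimage of such a circle $\nabla m_2=0$ almost everywhere, so one-sided limits can be used there.

**Step 2:** *The ansatz for $0\le v\le\sin\alpha$.* The arc (2) meets the latitude $v$ at the longitude $\varphi_0$ given by
$$\rho\cos\varphi_0=aD\cos\theta,\qquad\rho\sin\varphi_0=R\xi\cos\theta. \tag{12}$$
At this point, the optimal planar wall with $\varepsilon=1$ has the gradient $X_0=R\xi\,n\otimes\rho^{-1}(q,-as)$. That is,
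$$X_0'=\sin\varphi_0\begin{pmatrix}q&-bv\\-b\mu&cv\end{pmatrix},\qquad |X_0|^2=W,\quad\det X_0'=0,\quad\Pi:X_0=0 .$$
We want $A'$ to take at $\varphi_0$ the value
$$X_0'-g\operatorname{cof}X_0'=\sin\varphi_0\begin{pmatrix}q-gcv&-b\beta\\-b(\mu+gv)&cv-gq\end{pmatrix}. \tag{13}$$

Let
$$P=\int_0^vb\,(2-r)\,dv,\qquad\Psi_1=f_1(v)+b\beta\,m_1,\qquad\Psi_3=f_3(v)+bB\,m_3,$$
with $f_1(0)=f_3(0)=0$. By the definition of $N$ and $M$,
$$A'=\begin{pmatrix}\rho\frac{df_1}{dv}-bN\cos\varphi&-b\beta\sin\varphi\\[2pt] \rho\frac{df_3}{dv}-bM\sin\varphi&bB\cos\varphi\end{pmatrix}.$$
At $\varphi_0$ the second column agrees with that of (13), by (12) and the identity $cv-gq=Rb^2Dj$. We choose $f_1$ and $f_3$ so that the first columns agree as well. By Lemma 2(iv), $f_3$ is constant for $t\ge t_0$. Finally, set
$$\lambda=b\Lambda\,(\cos\varphi-\cos\varphi_0).$$

**Step 3:** *The defect has a double zero.* Fix $t\in(0,\omega)\setminus\{t_0\}$, so that $0<\varphi_0<\frac\pi2$, and let
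$$\mathcal R(\varphi)=[A']-(1-g^2)W.$$
By (13), $A'+g\operatorname{cof}A'=(1-g^2)X_0'$ at $\varphi_0$. Hence $\mathcal R(\varphi_0)=0$ and
$$\partial_\varphi\mathcal R(\varphi_0)=2(1-g^2)\big(X_0':\partial_\varphi A'-h\rho\sin\varphi_0\big).$$
Using (12) and then Lemma 2(ii), we find
$$X_0':\partial_\varphi A'=\frac{a\cos\theta\,\sin\varphi_0}{\rho}\Big(\xi(qN-cvB)+b^2D(v\beta+\mu M)\Big)=h\rho\sin\varphi_0 .$$
Thus $\partial_\varphi\mathcal R(\varphi_0)=0$.

**Step 4:** *Proof of (11) for $t<t_0$.* Here $g=\lambda=0$ and $\beta=v$. With $y=\cos\varphi-\cos\varphi_0$ and $z=\sin\varphi-\sin\varphi_0$,
$$b^{-2}\mathcal R=(N^2+B^2)y^2+(v^2+M^2)z^2+l_1y+l_2z,\qquad l_2=2(v^2+\mu M)\sin\varphi_0 .$$
By Step 3, $(l_1,l_2)$ is parallel to $(\cos\varphi_0,\sin\varphi_0)$. Since $2(y\cos\varphi_0+z\sin\varphi_0)=-y^2-z^2$, we obtain
$$b^{-2}\mathcal R=(N^2+B^2-v^2-\mu M)\,y^2-M(\mu-M)\,z^2 .$$
This is nonpositive by Lemma 2(iii).

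**Step 5:** *Proof of (11) for $t_0<t<\omega$.* Now $df_3/dv=0$, so $\mathcal R$ is a quadratic polynomial in $\cos\varphi$ with leading coefficient $b^2\Delta$. Step 3 gives $\mathcal R=b^2\Delta\,y^2$.

The mixed term $A':(\Pi'+g\operatorname{cof}\Pi')$ is also quadratic in $\cos\varphi$. Because $(1-gv)\beta+(v-g)M=U$, it equals
$$b\big(V\cos^2\varphi+U\sin^2\varphi\big)-(v-g)\rho\frac{df_1}{dv}\cos\varphi .$$
At $\varphi_0$ its value is $(1-g^2)X_0:\Pi=0$. It therefore factors as $-b\,y\,\mathcal L$, where
$$\mathcal L=\frac U{\cos\varphi_0}+(U-V)\cos\varphi .$$
Since $[\Pi']+(1-g^2)\rho^2=Z$, the left-hand side of (11) equals
$$b^2y^2\big(\Delta-2\Lambda\mathcal L+\Lambda^2Z\big).$$
If $\Lambda>0$, then $V\le U$, and so $\mathcal L\ge U-(U-V)=V$. Lemma 2(iv) now yields (11).

**Step 6:** *The polar cap $\rho\le h$.* In this step $\beta$ and $\Lambda$ denote their values at $t=\omega$. On the circle $\rho=h$ we have $B=0$, $\varphi_0=0$ and $W=2h(h-m_1)$. We can thus extend $\Psi_3$ and $P$ continuously by constants, and $\Psi_1$ by
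$$\Psi_1=\text{const}-\frac{b\beta}{2h}\,W .$$
As $|dW|\le2\sqrt W$ and $b\beta\le h$, we have $|A|^2\le W$ in the cap.

The function
$$T=A:\Pi=-\frac{b\beta}h\big(m_1-h-m_1(\rho^2-hm_1)\big)$$
is smooth, and equals $b\beta(1-\cos\varphi)(1+hm_1)$ on the circle. Hence
$$\lambda=-\vartheta\,T,\qquad\vartheta=\frac{\Lambda}{\beta(1+hm_1)},$$
is a Lipschitz extension of $\lambda$. If $\Lambda>0$, then $h^2\le\frac13$ and $\Lambda\le\beta/2$ by Lemma 2(iv). So $0\le\vartheta\le1$ in all cases. Since $|\Pi|^2=2$,
$$|A+\lambda\Pi|^2=|A|^2-2\vartheta(1-\vartheta)T^2\le W .$$
This is (11), because $g=0$ in the cap.

**Step 7:** *Proof of (ii).* Along the arc (2), $m\cdot n$ is constant. By (9) and (13), the derivative of $\Phi\cdot n$ with respect to arc length is $A:X_0/|X_0|=R\xi$. Thus
$$k_\theta\cdot n=2R^2\int_{-\omega}^\omega\xi\,dt=\sigma_B(\theta).$$
If $\theta=\theta_*$, then $t_0=0$ and $f_3\equiv0$. So $\Phi_3(m^\pm)=0$, and $k'_{\theta_*}=(\sigma_*,0)$. ∎

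## 4 Proof of Γ-convergence

### 4.1 Lower bound. Proof of Theorem 1

After passing to a subsequence, we may assume that $E_\varepsilon(m_\varepsilon)$ converges to its lower limit and that this limit is finite. We may also assume that $\varepsilon|\nabla m_\varepsilon|^2+W(m_\varepsilon)/\varepsilon$ converges weakly-$*$ to a measure $\mathfrak e$ on $\Omega$.

**Step 1:** *Testing Maxwell's equation.* Fix $\theta\ge\theta_*$ and $0\le\chi\in C_c^\infty(\Omega)$. The function $\chi\,p(m_\varepsilon)$ lies in $H^1_0(\Omega)$, and $\|\nabla m_\varepsilon\|_{L^2}\le C\varepsilon^{-1/2}$. Hence
$$\Big|\int_\Omega\chi\,p(m_\varepsilon)\,\nabla\cdot m_\varepsilon\,dx\Big|\le C\sqrt{\varepsilon Q_\varepsilon}\,\big(1+\varepsilon^{-1/2}\big)\to0,\qquad \varepsilon\int_\Omega|Y_\varepsilon||\nabla\chi|\,dx\le C\sqrt\varepsilon\to0 .$$
Testing (4) with $\chi$ and letting $\varepsilon\downarrow0$, we obtain
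$$\int\chi\,d\mathfrak e\ge-2\int_\Omega\Phi(m)\cdot\nabla\chi\,dx=\int_{J_m}\chi\;k_\theta\cdot\nu\,d\mathcal H^2 .$$

**Step 2:** *Conclusion.* The energy is invariant under $(x_2,m_2)\mapsto-(x_2,m_2)$ and under $(x_3,m_3)\mapsto-(x_3,m_3)$, the domain being reflected accordingly. Since $\nu_2=0$, the density of $\mathfrak e$ with respect to $\mathcal H^2$ on $J_m$ is therefore at least $k\cdot\nu'$ almost everywhere, for each $k$ in the set
$$\{(\pm k_{\theta,1},\pm k_{\theta,3}):\theta_*\le\theta\le\tfrac\pi2\}.$$
Take the supremum over a countable dense subset. By Proposition 2(ii) it is at least $\sigma(\nu)$. Hence
$$\lim_{\varepsilon\downarrow0} E_\varepsilon(m_\varepsilon)\ge\mathfrak e(\Omega)\ge E_0(m).\qquad∎$$

### 4.2 Upper bound. Proof of Theorem 2

By a *polygon* we mean a bounded open subset of the $x_1x_3$-plane whose boundary consists of finitely many disjoint simple polygonal loops. The tilt of an edge is the tilt of its normal. The next statement is proved in Appendix A.

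**Proposition 3.** *Let $\mathcal P$ be a polygon without edges parallel to the $x_3$-axis. There are Lipschitz maps $m_\varepsilon\colon\mathbb R^2\to\mathbb S^2$ with $\nabla\cdot m_\varepsilon'=0$ that converge in $L^1_{\rm loc}$ to $m^+$ in $\mathcal P$ and to $m^-$ outside. For every compact set $S$,*
$$\limsup_{\varepsilon\downarrow0}\int_S\Big(\varepsilon|\nabla m_\varepsilon|^2+\frac1\varepsilon W(m_\varepsilon)\Big)dx'\le\int_{\partial\mathcal P\cap S}\sigma_B(\theta)\,d\mathcal H^1 .$$
*If a line $\{x_3={\rm const}\}$ meets $\partial\mathcal P$ only in vertices whose two edges are mirror images in that line, then $m_{3,\varepsilon}=0$ can be arranged on it.*

Let $m\in X_0$. By standard approximation of sets of finite perimeter and Reshetnyak's continuity theorem [1], there are polygons that converge to $\{m=m^+\}$ in $L^1(\Omega')$ and satisfy
$$\int_{\partial\mathcal P\cap\overline{\Omega'}}\sigma(\nu)\,d\mathcal H^1\to E_0(m).$$
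After a small rotation, no edge is parallel to the $x_3$-axis.

Consider an edge of tilt $\theta<\theta_*$. Apart from arbitrarily short pieces at its ends, we replace it by a fine zigzag that is monotone in $x_3$ and whose facets have tilt $\theta_*$. This multiplies length by $\cos\theta/\cos\theta_*$. So the zigzag has $\sigma_B$-energy $\sigma_*\cos\theta=\sigma(\nu)$ per unit length of the original edge.

We apply Proposition 3 to the resulting polygons and regard $m_\varepsilon$ as independent of $x_2$. The last term of (1) vanishes, and a diagonal argument completes the proof. ∎

*Proof of Corollary 1.* For the upper bound, choose a polygon whose left boundary is a zigzag of tilt $\theta_*$ with vertices on the lines $x_3=\pm1,\pm3$. Let its other edges be far away from the middle facet. Restrict the maps of Proposition 3 to a neighborhood of that facet in the film, and extend them by $m^\pm$. This is possible because, by their construction, they equal $m^\pm$ outside a small neighborhood of $\partial\mathcal P$.

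These maps are divergence-free and have $m_3=0$ on both surfaces. Hence $H=0$, and their energy is at most $2\ell\sigma_*+o(1)$.

For the lower bound we use [4, Lemma 1], which reads as follows. *Let $u_k\colon\mathbb R\to\mathbb R$ be continuous and bounded in $\dot H^1$, with $\limsup_{-\infty}u_k<0<\liminf_{+\infty}u_k$. Then suitable translates converge locally uniformly, along a subsequence, to a function $u$ with $\limsup_{-\infty}u\le0\le\liminf_{+\infty}u$.*

Let $m_\varepsilon$ be admissible and of bounded energy. Let $u_\varepsilon(y)$ be the mean of $\phi(m_{2,\varepsilon})$ over $\Sigma\cap\{y<x_1<y+1\}$. The derivative of $u_\varepsilon$ is bounded in $L^\infty$ and, by (6), in $L^1$. So the lemma applies.

After translation, Proposition 1 gives a local limit $m$, whose jump set has finite area by (6). By the relative isoperimetric inequality, $m$ approaches a pure phase in the mean as $x_1\to\pm\infty$. The lemma identifies these phases as $m^\pm$. Therefore $\int_{J_m}|\nu_1|\,d\mathcal H^2\ge2\ell$. Theorem 1, applied on large boxes, and (5) give the claim. ∎

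## Appendix A. Construction of stray-field free polygonal walls

*Proof of Proposition 3.* We construct $\psi\colon\mathbb R^2\to\mathbb R$ with $|\nabla\psi|\le1$ and set
$$m'=(\partial_3\psi,-\partial_1\psi),\qquad m_2=\pm\sqrt{1-|\nabla\psi|^2}. \tag{14}$$
Both phases correspond to $\psi_0=hx_3$.

Call $\Theta\in C^{2,1}(\mathbb R)$ a *profile* if it is odd and its derivative $\dot\Theta$ has the following properties: it has compact support, takes values in $[0,1]$, and equals $1$ only at $0$, where the maximum is nondegenerate. For any two profiles,
$$|\Theta-\tilde\Theta|\le C(1-\dot\Theta). \tag{15}$$
Let $\Theta_0$ be the profile with $\dot\Theta_0(y)=\cos^2(\pi y/4)$ for $|y|\le2$ and $\dot\Theta_0=0$ otherwise. Then $\Theta_0(\pm2)=\pm1$, and
$$\dot\Theta_0(y)+\dot\Theta_0(\tilde y)\le1\quad\text{if }\tilde y\ge y+2, \tag{16}$$
with equality if $\tilde y=y+2$ and $-2\le y\le0$.

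**Step 1:** *Smoothing the polygon.* The boundary $\partial\mathcal P$ is a union of graphs over the $x_1$-axis. They meet in pairs at *tips*, the local extrema of $x_1$. Fix a small $\delta>0$ and round all other corners on the scale $\delta$.

Consider a tip, say at the origin with both edges in $\{x_1<0\}$. For $x_1>-\delta$ we modify the two graphs to smooth graphs $\Gamma^+$ and $\Gamma^-$. We require that $\Gamma^+$ lies strictly above $\Gamma^-$ for $x_1<0$, and that both continue along the segment $[0,3\delta]\times\{0\}$. Symmetric tips are treated symmetrically. The modified parts have total length $O(\delta)$.

Near each graph, let $f$ be the smooth solution of
$$|\nabla(\psi_0+f)|=1,\qquad f=0\text{ on the graph},$$
whose upward normal derivative is $R(1-c)\ge1-h$. Here $R$ and $c$ refer to the local tilt. This Cauchy problem is noncharacteristic, since the normal derivative of $\psi_0+f$ is $R>0$.

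At a tip, the two solutions $f^\pm$ equal $(1-h)x_3$ for $x_1\ge0$. Their difference is constant along the flow of $\nabla(2\psi_0+f^++f^-)$. Near the common segment this flow is transversal to $\Gamma^+$, and $f^-\ge0=f^+$ on $\Gamma^+$. Hence $f^-\ge f^+$ near that segment.

**Step 2:** *The tips.* Near $\Gamma^\pm$, for $-2\delta\le x_1\le\delta$, put
$$u=\varepsilon\,\Theta_0\Big(\frac{f^+}\varepsilon-1\Big)+\varepsilon\,\Theta_0\Big(\frac{f^-}\varepsilon+1\Big). \tag{17}$$
Away from its own graph, each summand is understood as the constant $\pm\varepsilon$.

By (16), $\nabla(\psi_0+u)$ is a convex combination of $\nabla\psi_0$ and $\nabla(\psi_0+f^\pm)$. So it has length at most one. Its length equals one on the curves $\{f^\pm=\pm\varepsilon\}$ and on the segment of $\{x_1=0\}$ between them.

For $x_1\ge\delta$ we multiply (17) by $1-\eta^2(x_1)$, where $\eta$ rises smoothly from $0$ at $\delta$ to $1$ at $2\delta$. There, for small $\varepsilon$,
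$$|\nabla(\psi_0+u)|^2\le\big(1-(1-h)\eta^2\big)^2+C_\delta\varepsilon^2\eta^2\le1 .$$
At a symmetric tip, $u$ vanishes on the line of symmetry.

**Step 3:** *The edges.* To each edge we assign a profile for which $\psi_0+\varepsilon\Theta(f/\varepsilon)$ describes a planar wall (2) with energy as close to $\sigma_B$ as we wish. To obtain it, approximate the optimal angle $t$ by a smooth odd monotone function that has positive slope at $0$ and equals $\pm\omega$ outside a compact set. Then put $\dot\Theta=(\cos t-c)/(1-c)$.

Along each graph, away from the tips, define
$$u=\varepsilon\,\kappa(x_1)+\varepsilon\,\Theta\Big(\frac f\varepsilon-\kappa(x_1),\,x_1\Big). \tag{18}$$
Here $\Theta(\cdot,x_1)$ is a convex combination of $\Theta_0$ and the edge profiles. Both it and $\kappa$ depend smoothly on $x_1$, and they are chosen as follows.

- At distance more than $3\delta$ in $x_1$ from the vertices of the graph, $\kappa=0$ and $\Theta$ is the profile of the edge.
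- Next to a tip, $\Theta=\Theta_0$ and $\kappa=\pm1$ on $\Gamma^\pm$. Then (18) agrees with (17) for small $\varepsilon$.

Differentiating (18) and using (15), we obtain
$$|\nabla(\psi_0+u)|\le\dot\Theta+h(1-\dot\Theta)+C_\delta\varepsilon(1-\dot\Theta)\le1 ,$$
with equality on $\{f=\varepsilon\kappa\}$.

**Step 4:** *The tails.* So far $u$ is defined in a fixed small neighborhood of the graphs. Outside a $C\varepsilon$-neighborhood of them, it is $O_\delta(\varepsilon)$ in $C^3$. Set $\psi=\psi_0+\chi u$, with a cutoff function $\chi$ that is independent of $\varepsilon$ and equals one near the graphs. Since $h<1$, we have $|\nabla\psi|\le1$ everywhere for small $\varepsilon$.

The curves $\{f=\varepsilon\kappa\}$, closed up by the short segments from Step 2, bound a set that converges to the smoothed polygon. On its boundary $|\nabla\psi|=1$. In (14) we choose the sign $+$ inside this set and $-$ outside. Then $m$ is continuous, and $m'$ is divergence-free. On a line as in the statement, $\psi=\psi_0$ is constant, so $m_3=0$.

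**Step 5:** *Energy estimate.* For small $\varepsilon$ we have $|D^2\psi|\le C/\varepsilon$ and $|D^3\psi|\le C/\varepsilon^2$, with $C$ independent of $\delta$.

Every nonnegative $w\in C^{1,1}(\mathbb R^2)$ satisfies $|\nabla\sqrt w|^2\le\frac12\|D^2w\|_\infty$. For $C^2$ functions this is proved in [4, Appendix], and the general case follows by mollification. With $w=1-|\nabla\psi|^2$ we get $|\nabla m|\le C/\varepsilon$. The energy thus consists of three parts.

- The $C\varepsilon$-neighborhood of the graphs near the vertices contributes $O(\delta)$.
- Along the rest of each edge, $m$ is exactly the chosen planar wall.
- Elsewhere, $W(m)+|\nabla m|^2$ is $O_\delta(\varepsilon^2)$ and has bounded support. This contributes $O_\delta(\varepsilon)$.

We let $\varepsilon\downarrow0$, then $\delta\downarrow0$, then improve the profiles, and take a diagonal family. ∎

## Appendix B. Proof of Lemma 2

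By Lemma 1, $K>1$ and
$$\Upsilon:=K(K+c)\ge\tfrac14(9-c^2)\ge2 .$$

**Step 1:** *The function $\gamma$.* Using $K\xi=D-D_0$ and $K+q-Ks^2=qD$, one computes
$$\frac d{dt}\frac{\xi^2}D=-\frac{s\xi(D+D_0)}{D^2},\qquad\frac d{dt}\frac{Ks\,\xi^2}{D}=\xi\,(2q-c-K-F). \tag{19}$$
The second formula gives $\int_0^\omega\xi F=(K_*-K)I_1\le0$.

Both $(K+q)/D$ and $1+D_0/D$ increase strictly with $t$, and hence so does $F$. In particular $F(0)<0$. At the other end, $F(\omega)=(K+c)(1-Kc)/D_0$.

If $Kc\ge1$, then $F\le0$ and $\gamma\equiv0$. We put $t_0=\omega$.

If $Kc<1$, there is $t_0<\omega$ such that $\gamma=0$ and $F<0$ on $[0,t_0]$, while $\gamma>0$ on $(t_0,\omega)$. The function $\gamma$ is smooth on $[t_0,\omega]$, since $\xi$ has a simple zero at $\omega$. For $K=K_*$ we are in this case, with $t_0=0$.

Let $\hat F=-F\ge0$ on $(0,t_0)$ and $\hat F=0$ on $(t_0,\omega)$. By (19),
$$\xi\dot\gamma=\Big(1+\frac{D_0}D\Big)s\gamma-D(F+\hat F),\qquad\frac d{dt}(\xi^2j)=\xi\,(2q-c-K+\hat F). \tag{20}$$

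**Step 2:** *Algebraic identities.* Since $dv=Rq\,dt$, the definitions and (20) give
$$N=v\beta+\rho^2(1-r-r\dot\gamma),\qquad M=vB+\frac{\rho^2}q\,(K-\hat F-sj). \tag{21}$$
By (8), $\rho^2-R^2q\xi=a^2D$. Hence $qM=\rho^2(K-\hat F)-a^2s(Ks-\gamma)$. Using (8) once more,
$$M=\mu+gv-\rho^2\hat F/q. \tag{22}$$

Now insert (21) into the left-hand side of (ii). We have
$$\xi q+b^2D=\frac{\rho^2}{R^2},\qquad Dq-\xi=\frac{K\rho^2}{R^2}.$$
So that side equals $\rho^2$ times
$$s^2+cs\gamma-cD_0sj+\xi^2-c\,\xi\dot\gamma+cD(K-\hat F).$$
By (20) and the definition of $j$, all terms containing $\gamma$ or $\hat F$ cancel. What remains is
$$s^2+\xi^2-\frac{cD_0Ks^2}D+cD(F+K)=s^2+\xi^2+c(K+q)+cqD_0-c^2D=1+Kc .$$
This proves (ii).

**Step 3:** *Bounds on $\gamma$.* We claim that on $(t_0,\omega)$
$$\gamma\le\tfrac12Ks,\qquad0\le\dot\gamma\le\tfrac23(\Upsilon-1). \tag{23}$$

Let $\kappa=\frac{K-c}{2(1-c)}\ge\frac K2$. By (7),
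$$\xi(2q-c-K)-\kappa\frac d{dt}\Big(\xi^2\tan\frac t2\Big)=\xi^2\Big(2-2\kappa-\frac\kappa{1+q}\Big).$$
The last bracket decreases in $t$, and the integral of this expression over $(0,\omega)$ is $(K_*-K)I_1\le0$. So its integral over $(t,\omega)$ is nonpositive too. By (20), this means $j\ge\kappa\tan\frac t2$. Since $D\ge1+q$, we obtain
$$\gamma=Ks-Dj\le(K-\kappa)s\le\tfrac12Ks.$$

For the derivative, introduce
$$G(q)=\frac{D^2F}{D+D_0}=K+q-(K+c)\frac{D^2}{D+D_0}.$$
Then $G(1)<0$. Because $\Upsilon\ge2$ and $D\ge D_0$,
$$-\frac{dG}{dq}=\Upsilon\Big(1-\frac{D_0^2}{(D+D_0)^2}\Big)-1\in\big[\tfrac12(\Upsilon-1),\ \Upsilon-1\big].$$
In particular $G\le(\Upsilon-1)(1-q)$, and therefore
$$\frac d{dt}\frac Gs=-\frac{dG}{dq}-\frac{qG}{s^2}\ge(\Upsilon-1)\Big(\frac12-\frac q{1+q}\Big)\ge0 .$$

Let $\langle\cdot\rangle$ be the mean over $(t,\omega)$ with respect to the positive measure $-d(\xi^2/D)$. By (19) and (20), with $\vartheta=D_0/D\in(0,1]$,
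$$\gamma=\langle G/s\rangle,\qquad\xi\dot\gamma=(1+\vartheta)(s\gamma-G).$$
As $G/s$ is nondecreasing, $\dot\gamma\ge0$.

Next, $G$ increases with $t$ and $1/s$ decreases. Chebyshev's inequality gives $0<\gamma\le\langle G\rangle\langle1/s\rangle$, and hence $s\gamma\le\langle G\rangle$. Thus
$$s\gamma-G\le(\Upsilon-1)(q-\langle q\rangle).$$
Integration by parts and the convexity of $y\mapsto1/y$ yield
$$q-\langle q\rangle=\xi\int_0^1\frac{y^2\,dy}{\vartheta+(1-\vartheta)y}\le\xi\Big(\frac\vartheta3+\frac{1-\vartheta}2\Big).$$
Since $(1+\vartheta)(3-\vartheta)\le4$, (23) follows.

As a consequence, on all of $[0,\omega]$,
$$0\le g\le\frac{rv}2,\qquad0\le B\le(1-r)\,v\,\frac\mu{1+\mu}. \tag{24}$$

**Step 4:** *Proof of (i).* In view of (24), it remains to show $(s+c\gamma)^2\le D_0$ at $t=\omega$. This is clear if $\gamma\equiv0$.

Otherwise, at $t=\omega$ we have $\mu=Kc\in(c^2,1)$ and $s\gamma=G(c)=\frac12(K+c)(1-\mu)$. Thus
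$$s+c\gamma=\frac{(1+\mu)(2-\mu-c^2)}{2s}.$$
From $c^2\le\mu(2-\mu)$ we get $(2-\mu-c^2)^2\le(2-\mu)^2s^2$. Together with $(1+\mu)(2-\mu)^2\le4$, this gives $(s+c\gamma)^2\le1+\mu=D_0$.

**Step 5:** *Proof of (iii).* On $(0,t_0)$, (22) gives $M\le\mu$. Formula (21) becomes
$$N=1-r\rho^2\in[0,1],\qquad\mu M=\mu vB+\rho^2K\Big(\xi+\frac{(K+q)D_0}{D^2}\Big).$$
We have $K+q\ge D$ and $K\xi+D_0/D\ge1$. Also $\mu v\ge B$ by (24). Hence
$$v^2+\mu^2\ge v^2+\mu M\ge1+B^2\ge N^2+B^2, \tag{25}$$
and in particular $M\ge0$.

**Step 6:** *The sign of $\Delta$ on $[t_0,\omega]$.* Assume $t_0<\omega$, so that $r\mu=Kc<1$. At the endpoints we use one-sided values. By (22), $M=\mu+gv$, and
$$\begin{aligned}\beta^2+M^2-2g\beta M&=(1-g^2)(v^2+\mu^2+2gv\mu)\\&=(1-g^2)\beta^2+(1-g^2)^2\mu^2.\end{aligned} \tag{26}$$
By (8), $\rho^2=\mu(\mu+r)/\Upsilon$. By (23), $1+\dot\gamma\le\frac56\Upsilon$. Together with (21) and $\beta\ge v$, this gives
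$$-\tfrac56\mu\ \le\ 1-\tfrac56\,r\mu(\mu+r)\ \le\ N\ \le\ v\beta+(1-r)\rho^2. \tag{27}$$
Since $\sqrt{1-g^2}\ge\frac{\sqrt3}2>\frac56$, one of the following three cases occurs.

*Case 1: $|N|\le\sqrt{1-g^2}\,\mu$.* By (24), $B\le(1-r)v\le\sqrt{1-g^2}\,v$. The first line of (26) gives $\Delta\le0$.

*Case 2: $N>\sqrt{1-g^2}\,\mu$ and $\rho^2>\frac13$.* Then $v^2\le\frac23$ and $g^2\le\frac12r^2\rho^2$. By (27) and the Cauchy–Schwarz inequality,
$$N^2\le\big(v^2+(\rho^2-g^2)\big)\Big(\beta^2+\frac{(1-r)^2\rho^4}{\rho^2-g^2}\Big)\le(1-g^2)\Big(\beta^2+\frac{(1-r)^2\rho^2}{1-r^2/2}\Big).$$
By (26), $\Delta\le0$ will follow from
$$\frac{(1-r)^2\rho^2+B^2}{1-r^2/2}\le(1-g^2)\mu^2. \tag{28}$$

Since $b^2\le c\le q$, we have $\rho^2=(q^2+b^2)/(1+b^2)\le q$. Hence $\mu\ge q\ge\frac13$, and
$$\rho^2\le q^2+c\le(1+3r)q^2.$$
Moreover, $K^2\ge\frac14(3-r)^2\ge\frac94(1-r)$. These bounds and (24) yield
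$$(1-r)\rho^2\le\tfrac49(1+3r)\mu^2,\qquad B^2\le\tfrac38(1-r)^2\mu^2 .$$
Now $\frac49(1+3r)+\frac38(1-r)\le1+r$. So the numerator in (28) is at most $(1-r^2)\mu^2\le(1-r^2/2)^2\mu^2$, and (28) follows.

*Case 3: $N>\sqrt{1-g^2}\,\mu$ and $\rho^2\le\frac13$.* We claim that
$$\Delta Z\le V^2,\qquad\tfrac15Kc\le V\le U. \tag{29}$$
By (24) and (27),
$$B\le vN\le(1-r\rho^2)\beta .$$
We evaluate $\Delta-2yV+y^2Z$ at $y=vN/2$. The terms containing $B$ add up to
$$B\big(B-vN-gN(2-v^2)\big)\le0.$$
By (26), the sum of the other terms is at most $(1-g^2)\big(N^2\,\mathcal F(g)-\beta^2\big)$, where
$$\mathcal F(g)=\frac{(1-v^2/2)^2+v^2/4+gv(1-v^2/2)}{1-g^2}+\frac{v^2\rho^2}4 .$$
This function is increasing and convex in $g\in[0,1)$, with
$$\mathcal F(0)=\tfrac12(1+\rho^2),\qquad \mathcal F(v/2)\le1+\tfrac14\rho^2.$$
As $g\le rv/2$,
$$\mathcal F(g)\le(1-r)\frac{1+\rho^2}2+r\Big(1+\frac{\rho^2}4\Big)\le v^2(1+2r\rho^2).$$
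The last inequality is affine in $r$, and it holds at $r=0$ and $r=1$ because $\rho^2\le\frac13$. Consequently
$$N^2\mathcal F(g)\le\beta^2(1-r\rho^2)^2(1+2r\rho^2)\le\beta^2 .$$
So the quadratic $\Delta-2yV+y^2Z$ takes a nonpositive value, which proves $\Delta Z\le V^2$.

Next, $V\ge(v-g)N\ge\frac14v\mu\ge\frac15Kc$. Finally,
$$(v-g)N\le\Big(1-\frac gv\Big)\beta\le(1-g^2)\,v\,(1+r\mu),\qquad(1-gv)B\le(1-g^2)(1-r)\,v\mu .$$
Adding these two estimates gives $V\le U$. This proves (29).

**Step 7:** *Proof of (iv).* If $t_0=\omega$, take $\Lambda=0$. Otherwise set
$$\Lambda=\frac{\Delta_+}{\max\{V,\ Kc/5\}}\qquad\text{on }[t_0,\omega].$$
This function is Lipschitz, and it is positive only in Case 3. There $\Lambda=\Delta/V\le V/Z$, so
$$\Delta-2\Lambda V+\Lambda^2Z=\Lambda(\Lambda Z-V)\le0.$$
Where $\Lambda=0$ we have $\Delta\le0$, and the inequality holds as well.

At $t_0$ we have $g=0$. If we are not in Case 1, then $0\le N\le1$ by (27), and $\Delta\le1+B^2-v^2-\mu^2$. This is nonpositive: for $t_0>0$ by (25) and continuity, and for $t_0=0$ because $K>1$. So $\Lambda(t_0)=0$, and we may extend $\Lambda$ by zero to $[0,t_0]$.

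At $t=\omega$ we have $B=0$, $N\le\beta$ and $Z\ge2(1-g)$. If $\Lambda(\omega)>0$, it follows that
$$\Lambda(\omega)\le\frac{(v-g)N}{Z}\le\frac\beta2 .\qquad∎$$
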